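\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{A Liouville theorem and the classification of blow-up\\
for degenerate and fractional Fujita equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the Liouville theorem of Giga--Kohn and Merle--Zaag for nonnegative solutions of
$\partial_tu+Au=u^p$, where $A$ is a symmetric diffusion operator whose heat kernel satisfies
Gaussian or stable-like estimates. Up to and including the Sobolev exponent, type~I ancient
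solutions are constant in space, and type~I blow-up is governed by the ODE $u'=u^p$.
This covers the fractional Laplacian of every order in every dimension, operators with
degenerate or singular weights, and operators with measurable coefficients.
The proof uses neither a monotonicity formula in similarity variables nor a Pohozaev identity.
It rests on an energy estimate for the difference between the solution and its minimum over
later times. For the fractional Laplacian we also find the blow-up profile of all nonnegative
solutions in the subcritical range.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper deals with nonnegative solutions of
\begin{equation}
\label{eq:1.1}
\partial_tu+Au=u^p,
\end{equation}
where $1<p<\infty$ and $A$ is a symmetric diffusion operator. The main examples are
$$
A=-\mbox{div}(w(x)\nabla\,\cdot\,)\qquad\mbox{and}\qquad A=(-\Delta)^s,\quad 0<s<1,
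$$
on $\R^N$. Fujishima, Kawakami and Sire \cite{FKS} studied the Fujita exponent of the first
operator for power weights $w$. They proposed it as a step towards a parabolic theory for the
second one, whose Fujita exponent is due to Sugitani \cite{S}. Such results say when solutions
must blow up. Our purpose is to determine how they blow up.
\vspace{5pt}

We treat both operators together, through their fundamental solutions.
Let $(X,d)$ be a complete metric space with a Borel measure, written $dx$, and let $V(x,r)$ be
the measure of the ball $B(x,r)$. Let $0<s\le1$ and let $\Gamma$ be continuous on
$X\times X\times(0,\infty)$. Throughout the paper we assume that, for some $C_*\ge1$ and $\eta>0$,
the following hold for all points and all $r,t,t'>0$.
\begin{itemize}
\item[(K0)] $0<V(x,2r)\le C_*V(x,r)<\infty$.
\item[(K1)] $\Gamma(x,y,t)=\Gamma(y,x,t)$ and $\int\Gamma(x,y,t)\,dy=1$.
\item[(K2)] $\Gamma(x,y,t+t')=\int\Gamma(x,\xi,t)\Gamma(\xi,y,t')\,d\xi$.
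\item[(K3)] If $s=1$, then
$$
\frac{e^{-C_*d(x,y)^2/t}}{C_*V(x,\sqrt t)}\le\Gamma(x,y,t)\le\frac{C_*e^{-d(x,y)^2/(C_*t)}}{V(x,\sqrt t)}.
$$
If $s<1$, then $C_*^{-1}G\le\Gamma\le C_*G$, where
$$
G(x,y,t):=\frac{t}{\rho^{2s}V(x,\rho)},\qquad\rho:=t^{\frac1{2s}}+d(x,y).
$$
\item[(K4)] $\int|\Gamma(x,y,t)-\Gamma(x',y,t)|\,dy\le C_*\big(t^{-\frac1{2s}}d(x,x')\big)^\eta$.
\end{itemize}
We set $[S(t)f](x):=\int\Gamma(x,y,t)f(y)\,dy$, and $-A$ is the generator of $S(t)$.

\begin{definition}
\label{Definition:1.1}
A solution of \eqref{eq:1.1} on an open interval $I$ is a nonnegative Borel function $u$ on
$X\times I$, bounded on $X\times I'$ for each compact $I'\subset I$, such that
\begin{equation}
\label{eq:1.2}
u(t)=S(t-t_1)u(t_1)+\int_{t_1}^tS(t-t')u(t')^p\,dt'
\end{equation}
for all $t_1<t$ in $I$. It is ancient if $I=(-\infty,0)$.
A solution on $(0,T)$ has the initial function $\varphi\in L^\infty$ if it is bounded near $t=0$
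and \eqref{eq:1.2} also holds with $t_1=0$ and $u(0)=\varphi$.
It blows up at $T<\infty$ if $\|u(t)\|_\infty$ is unbounded as $t\to T$.
\end{definition}
We write
$$
\beta:=\frac1{p-1},\qquad\kappa:=\beta^\beta,\qquad
p_S(n):=\frac{n+2s}{n-2s}\ \ \mbox{if $n>2s$},\qquad p_S(n):=\infty\ \ \mbox{if $n\le2s$}.
$$
The positive solutions of $u'=u^p$ are $\kappa(T-t)^{-\beta}$. Blow-up is of type~I if
$(T-t)^\beta\|u(t)\|_\infty$ stays bounded as $t\to T$.
\vspace{5pt}

Let us recall what is known. For $A=-\Delta$ and $p\le p_S(N)$, Giga and Kohn \cite{GK1} proved
that for a type~I solution $(T-t)^\beta u$ tends to $0$ or $\kappa$ at each point, and in
\cite{GK3} they excluded the limit $0$ at blow-up points. Merle and Zaag \cite{MZ} showed that
type~I ancient solutions are constant in space in the subcritical range. The refined theory of
blow-up is built on these theorems. Their proofs use a monotonicity formula and a Pohozaev identity
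with Gaussian weight, and both depend on exact cancellations for the Laplacian.

No such identities are available for rough coefficients, and for $(-\Delta)^s$ the cancellations fail.
Deng, Sire, Wei and Wu \cite{DSWW} estimated the resulting errors by means of the explicit Poisson
kernel. They obtained the Giga--Kohn classification, also for sign-changing solutions, when
$s=1/2$, $N\le4$ and $p$ is below a certain exponent smaller than $p_S(N)$, under a decay
condition on $\nabla u$. Recently Sire, Wei, Wu and Ye \cite{SWWY} reached the Sobolev exponent
for the different operator $(\partial_t-\Delta)^s$, using Hermite expansions. They point out that no
substitute for these expansions is known for $\partial_t+(-\Delta)^s$. To our knowledge, even
the classification of positive self-similar solutions in the full subcritical range has been open
for this operator.
\vspace{5pt}

Our main result is the following Liouville theorem.

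\begin{theorem}
\label{Theorem:1.1}
Assume that $V(o,R)\le CR^n$ for some $o\in X$ and all $R\ge1$, and let $p\le p_S(n)$.
Let $u$ be an ancient solution of \eqref{eq:1.1} such that
\begin{equation}
\label{eq:1.3}
\sup_{t<0}|t|^\beta\|u(t)\|_\infty<\infty.
\end{equation}
Then either $u\equiv0$ or $u(x,t)=\kappa(T_0-t)^{-\beta}$ for some $T_0\ge0$.
\end{theorem}

It leads to the classification of type~I blow-up.

\begin{theorem}
\label{Theorem:1.2}
Assume that $V(x,R)\le C(R/r)^nV(x,r)$ for all $x\in X$ and $0<r\le R\le1$, and let $p\le p_S(n)$.
Let $u$ be a solution of \eqref{eq:1.1} on $(0,T)$ with type~I blow-up at $T$.
\begin{itemize}
\item[\rm(i)] As $t\to T$,
$$
(T-t)^\beta\|u(t)\|_\infty\to\kappa,\qquad(T-t)^{\beta+1}\|\partial_tu(t)-u(t)^p\|_\infty\to0.
$$
\item[\rm(ii)] For each $a\in X$ there is $\ell(a)\in\{0,\kappa\}$ such that, for every $R>0$,
$(T-t)^\beta u(x,t)\to\ell(a)$ as $t\to T$, uniformly for $d(x,a)\le R(T-t)^{1/(2s)}$.
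\item[\rm(iii)] If $s=1$ and $\ell(a)=0$, then $u$ is bounded near $(a,T)$.
\end{itemize}
\end{theorem}

For the fractional Laplacian we can go further and find the profile.

\begin{theorem}
\label{Theorem:1.3}
Let $A=(-\Delta)^s$ on $\R^N$, where $0<s<1$ and $N\ge1$. Let $u$ be a solution with initial
function $\varphi$ which blows up at $T$. Assume that $p<p_S(N)$, or that $p=p_S(N)$ and the blow-up
is of type~I. Then assertions {\rm(i)} and {\rm(ii)} of Theorem~\ref{Theorem:1.2} hold.
Moreover, with $\Sigma:=\{a:\ell(a)=\kappa\}$, we have:
\begin{itemize}
\item[\rm(i)] $\|u(t)\|_\infty=\kappa(T-t)^{-\beta}\big(1+O((T-t)^{1-s})\big)$ as $t\to T$.
\item[\rm(ii)] For each $a\in\Sigma$ there is a symmetric matrix $Q_a\ge0$ such that
\begin{equation}
\label{eq:1.4}
\lim_{t\to T}(T-t)^\beta u\big(a+\sqrt{T-t}\,\xi,t\big)=\kappa\,(1+Q_a\xi\cdot\xi)^{-\beta}
\end{equation}
locally uniformly in $\xi\in\R^N$. For $a\notin\Sigma$ the limit is $0$.
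\item[\rm(iii)] If $\varphi(x)\to0$ as $|x|\to\infty$, then $\Sigma$ is compact and nonempty.
If $\varphi$ is radial, nonincreasing and nonconstant, then $0\in\Sigma$ and $Q_0>0$.
\end{itemize}
\end{theorem}

The length scale in \eqref{eq:1.4} is $\sqrt{T-t}$ for every $s<1$. It is much larger than the
self-similar scale $(T-t)^{1/(2s)}$, and it lacks the logarithmic factor of the classical case \cite{V}.

For concrete operators, the first two theorems read as follows.

\begin{corollary}
\label{Corollary:1.1}
The conclusions of Theorems~\ref{Theorem:1.1} and~\ref{Theorem:1.2} hold on $\R^N$ in the following cases.
\begin{itemize}
\item[\rm(a)] $A=(-\Delta)^s$, or more generally $A$ has a symmetric measurable jump kernel comparable
to $|x-y|^{-N-2s}$, with $0<s<1$ and $(N-2s)p\le N+2s$.
\item[\rm(b)] $A$ is a uniformly elliptic operator in divergence form with symmetric bounded
measurable coefficients, and $(N-2)p\le N+2$.
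\item[\rm(c)] $A=-{\rm div}(w\nabla\,\cdot\,)$, where $w=|x_1|^\alpha$ with $0\le\alpha<1$ or
$w=|x|^\alpha$ with $-N<\alpha<\min\{2,N\}$, and $(N-2+\alpha)p\le N+2-\alpha$.
Here $d$ is the distance of the metric $w^{-1}|dx|^2$.
For Theorem~\ref{Theorem:1.2} with $\alpha<0$ we also require $(N-2)p\le N+2$.
\end{itemize}
In particular, for $A=(-\Delta)^s$ and $p\le p_S(N)$, a solution $(-t)^{-\beta}W((-t)^{-1/(2s)}x)$
with bounded $W\ge0$ has $W\equiv0$ or $W\equiv\kappa$.
\end{corollary}

\begin{remark}
\label{Remark:1.1}
{\rm The exponent in Theorems~\ref{Theorem:1.1} and~\ref{Theorem:1.2} cannot be raised. For $A=-\Delta$,
$3\le N\le10$ and every $p>p_S(N)$ there are nonconstant bounded positive self-similar profiles
(see \cite{QS}). Condition \eqref{eq:1.3} cannot be dropped, since there are positive steady states
when $p=p_S(N)$. We do not treat sign-changing solutions, nor the weight $|x_1|^\alpha$ with
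$\alpha<0$ and $N\ge2$.}
\end{remark}

The main new step is the proof that ancient solutions are nondecreasing in time
(Lemma~\ref{Lemma:3.2}). We subtract from $u(x,t)$ its minimum over later times and test the equation
with the time derivative of the difference. The nonlinear term becomes an exact derivative, and
the interaction with the minimum has a good sign. What remains is a term at a remote initial time,
which is negligible when $p\le p_S(n)$. This was suggested by the one-sided minimizing
property of mean convex flows (see \cite{DL}).

We then show, for every $p>1$, that nondecreasing ancient solutions satisfying \eqref{eq:1.3} are
constant in space. Here we use the function $\partial_tu-qu^p$ of Friedman and McLeod \cite{FM}.
For self-similar solutions with $A=-\Delta$, rigidity of this kind is known \cite{CH,WWW}.
The type~I bound needed in Theorem~\ref{Theorem:1.3} is an auxiliary step, for which we adapt
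the method of Guo, Ouyang and Xie \cite{GOX}.

\section{Preliminaries}
The letters $C$ and $c$ stand for positive constants which may change from line to line, and
$f\asymp g$ means $cg\le f\le Cg$.

We begin by checking the hypotheses for the operators of Corollary~\ref{Corollary:1.1}.
In cases (a) and (b) we use the Euclidean distance and $n=N$. Then (K1)--(K4) follow from \cite{CK}
and from the Nash--Aronson estimates \cite{A}, respectively.

In case (c) we have $s=1$ and $w=\delta^\alpha$, where $\delta(x)=|x_1|$ or $|x|$.
Estimating lengths of paths gives
$$
d(x,y)\asymp|x-y|\,(\delta(x)+|x-y|)^{-\alpha/2}.
$$
So a Euclidean ball $B$ with center $x$ and radius $r$ is comparable to the $d$-ball of radius
$r_B:=r(\delta(x)+r)^{-\alpha/2}$. This gives (K0) for Lebesgue measure. It also gives the volume
conditions of Theorems~\ref{Theorem:1.1} and~\ref{Theorem:1.2} with
\begin{equation}
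\label{eq:2.1}
n=\frac{2N}{2-\alpha}\qquad\mbox{and}\qquad n=\max\Big\{N,\frac{2N}{2-\alpha}\Big\},
\end{equation}
respectively. The weight belongs to $A_2$, and $w(B')/w(B)\ge c(r'/r)^{N+\max\{\alpha,0\}}$ for
Euclidean balls $B'\subset2B$ of radius $r'$. Since $\alpha<2$, the balance condition of Chanillo and
Wheeden \cite{CW} holds, and their theorem gives
$$
\int_B|f-f_B|^2\,dx\le Cr_B^2\int_B|\nabla f|^2w\,dx.
$$
By Sturm \cite{St}, doubling and this Poincar\'e inequality in the intrinsic distance imply
(K1)--(K4).
\vspace{5pt}

We return to the general setting. By (K0), (K3) and summation over dyadic annuli, for all $0<s\le1$,
\begin{equation}
\label{eq:2.2}
\Gamma\le CG,\qquad
\int\min\Big\{1,\frac{d(x,y)^2}{R^2}\Big\}\Gamma(x,y,t)\,dy\le CtR^{-2s}.
\end{equation}
Comparing the two bounds in (K3), we also find $L_0\ge1$ such that
\begin{equation}
\label{eq:2.3}
\Gamma(x,y,L_0\tau)\ge c\,\Gamma(x_0,y,\tau),\qquad[S(\tau){\bf 1}_B](x)\ge c
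\qquad\mbox{for}\quad x\in B:=B(x_0,\tau^{\frac1{2s}}).
\end{equation}
Let $BUC$ be the space of bounded uniformly continuous functions on $X$.

\begin{lemma}
\label{Lemma:2.1}
The semigroup $S(t)$ is strongly continuous and analytic on $BUC$, and $\|AS(t)\|\le C/t$,
where $C$ depends only on $s$ and $C_*$.
\end{lemma}
{\bf Proof.}
By (K4) and \eqref{eq:2.2}, $S(t)$ is a strongly continuous semigroup on $BUC$.
It is also a self-adjoint contraction semigroup on $L^2$. The spectral theorem, (K2) and (K0) give
$$
t^k|\partial_t^k\Gamma(x,y,t)|\le C_k\,\Gamma(x,x,t/2)^{\frac12}\Gamma(y,y,t/2)^{\frac12}
\le C_kG(x,y,t)\big(t^{-\frac1{2s}}\rho\big)^{b},
$$
where $b$ does not depend on $k$. We interpolate on $[t,2t]$ between this bound and $\Gamma\le CG$.
For $i=1,2$ and large $k$ we obtain
$$
t^i|\partial_t^i\Gamma|\le CG\,\big(t^{-\frac1{2s}}\rho\big)^{ib/k}\le CG\,\big(t^{-\frac1{2s}}\rho\big)^{s}.
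$$
The integral of the last expression in $y$ is bounded. Hence $S(t)$ is differentiable in operator
norm and $\|S'(t)\|\le C/t$, which implies analyticity.
$\Box$
\vspace{5pt}

We say that $\partial_tJ+AJ\le g$ if
$J(t)\le S(t-t_1)J(t_1)+\int_{t_1}^tS(t-t')g(t')\,dt'$ for all $t_1<t$.
For $J$ bounded on compact time intervals and $b(t)\ge0$, Gronwall's inequality gives the
comparison principle
\begin{equation}
\label{eq:2.4}
\partial_tJ+AJ\le b(t)J_+\quad\Longrightarrow\quad
\|J_+(t)\|_\infty\le\|J_+(t_1)\|_\infty\exp\int_{t_1}^tb(t')\,dt'.
\end{equation}
By \eqref{eq:1.2} and \eqref{eq:2.4}, a solution is either zero or everywhere positive.
Comparison with the ODE shows that a solution which blows up at $T$ satisfies
\begin{equation}
\label{eq:2.5}
\|u(t)\|_\infty\ge\kappa(T-t)^{-\beta}.
\end{equation}
We shall approximate $A$ by the bounded operators
$$
A_\eps f(x):=\frac{f(x)-[S(\eps)f](x)}\eps=\int(f(x)-f(y))\nu_\eps(x,y)\,dy,\qquad
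\nu_\eps:=\frac{\Gamma(\cdot,\cdot,\eps)}\eps.
$$

\begin{lemma}
\label{Lemma:2.2}
Let $u$ be a solution on $I$. Then $u\in C^1(I;BUC)\cap C(I;D(A))$, equation \eqref{eq:1.1} holds
pointwise, and $A_\eps u\to Au$ in $BUC$ as $\eps\to0$, locally uniformly in $t$. Furthermore,
\begin{equation}
\label{eq:2.6}
(\partial_t+A)\partial_tu=pu^{p-1}\partial_tu,\qquad(\partial_t+A)u^p\le pu^{p-1}u^p
\end{equation}
in the integral sense. If $[t-\tau,t]\subset I$ and $u\le K\tau^{-\beta}$ there, then
\begin{equation}
\label{eq:2.7}
\|Au(t)\|_\infty+\|\partial_tu(t)\|_\infty\le C(K,p,s,C_*)\,\tau^{-\beta-1}.
\end{equation}
\end{lemma}
{\bf Proof.}
By \eqref{eq:1.2}, (K4) and Lemma~\ref{Lemma:2.1}, $u$ and hence $u^p$ are locally H\"older continuous
in $t$ with values in $BUC$. The regularity of $u$ and \eqref{eq:2.7} then follow from the linear
theory of analytic semigroups \cite[Section~4.3]{Lu}. The convergence follows from
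$A_\eps u=\eps^{-1}\int_0^\eps S(\tau)Au\,d\tau$.
Translating \eqref{eq:1.2} in time and differentiating gives the first part of \eqref{eq:2.6}.
By convexity, $A_\eps(u^p)\le pu^{p-1}A_\eps u$. Thus, for $t'<t$,
$$
\frac d{dt'}S(t-t')u(t')^p=\lim_{\eps\to0}S(t-t')\big[\partial_t(u^p)+A_\eps(u^p)\big](t')
\le S(t-t')\big[pu(t')^{2p-1}\big],
$$
which gives the second part.
$\Box$
\vspace{5pt}

To {\it rescale at} $x_0\in X$ {\it by} $\lambda>0$ means the following. We divide $d$ by
$\lambda^{1/(2s)}$ and the measure by $V_0:=V(x_0,\lambda^{1/(2s)})$. We replace $\Gamma$ by
$V_0\Gamma(x,y,\lambda t)$ and $u$ by $\lambda^\beta u(x,\lambda t)$, and take $x_0$ as the base point.
This preserves \eqref{eq:1.2} and (K0)--(K4), with the same constants.

\begin{lemma}
\label{Lemma:2.3}
Let $(X_j,\Gamma_j)$ satisfy {\rm(K0)--(K4)} with fixed $s$, $C_*$, $\eta$, and let $o_j\in X_j$ with
$V_j(o_j,1)=1$. Let $u_j$ be solutions which, on each compact subinterval of $I$, are defined and
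uniformly bounded for large $j$. Then a subsequence of $(X_j,o_j)$ converges in the pointed measured
Gromov--Hausdorff sense to a space $(\tilde X,o)$. This space carries a kernel satisfying
{\rm(K0)--(K4)} and a solution $\tilde u$ on $I$ such that
$$
u_j(x_j,t)\to\tilde u(x,t),\qquad\partial_tu_j(x_j,t)\to\partial_t\tilde u(x,t)\qquad\mbox{whenever}\quad x_j\to x.
$$
\end{lemma}
{\bf Proof.}
We use Gromov's compactness theorem for doubling measures \cite[Section~11.4]{HKST}.
Along a subsequence, the spaces embed isometrically in one proper metric space, in which $o_j\to o$,
$X_j\to\tilde X$ locally in the Hausdorff sense, and the measures converge vaguely to a doubling
measure with support $\tilde X$.

By (K2)--(K4) and the proof of Lemma~\ref{Lemma:2.1}, the kernels $\Gamma_j$ are locally bounded and
equicontinuous. By \eqref{eq:1.2}, \eqref{eq:2.6} and \eqref{eq:2.7}, the functions $u_j$ and
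$\partial_tu_j$ satisfy Duhamel formulas with uniformly bounded data. Hence they are equicontinuous too.
We extract limits by the Arzel\`a--Ascoli theorem. The tails of all integrals are uniformly small by
\eqref{eq:2.2}, so (K1)--(K4) and \eqref{eq:1.2} pass to the limit, possibly with a larger $C_*$.
$\Box$

\section{Proof of Theorem~\ref{Theorem:1.1}}
We first construct the weight used to localize energy estimates.

\begin{lemma}
\label{Lemma:3.1}
Let $o\in X$ and $R>0$. There is a continuous function $\phi$ with $0<\phi\le C$, $\phi\ge1$ on
$B(o,R)$ and $\int\phi\le CV(o,R)$, such that
\begin{equation}
\label{eq:3.1}
\int\frac{(\phi(x)-\phi(y))^2}{\phi(x)+\phi(y)}\,\nu_\eps(x,y)\,dy\le C_0R^{-2s}\phi(x),\qquad x\in X,\quad\eps>0.
\end{equation}
The constants $C$ and $C_0$ depend only on $s$ and $C_*$.
\end{lemma}
{\bf Proof.}
Let $\chi(r):=\min\{1,(2-r)_+\}$ and
$$
\phi(x):=\sum_{k=0}^\infty4^{-sk}\frac{V(o,R)}{V(o,2^kR)}\,\chi\Big(\frac{d(o,x)}{2^kR}\Big).
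$$
The first three properties follow from (K0). With $r_x:=R+d(o,x)$ we also have
$$
\phi(x)\asymp\frac{R^{2s}V(o,R)}{r_x^{2s}V(o,r_x)},\qquad
|\phi(x)-\phi(y)|\le C\phi(x)\frac{d(x,y)}R\quad\mbox{if $d(x,y)\le R$}.
$$
If $d(x,y)\le r_x/2$, then $\phi(y)\asymp\phi(x)$. So the quotient in \eqref{eq:3.1} is always at most
$$
C\phi(x)\min\{1,d(x,y)^2/R^2\}+\phi(y){\bf 1}_{\{d(x,y)>r_x/2\}}.
$$
The first term is handled by \eqref{eq:2.2}. On the support of the second term,
$\nu_\eps\le C/(r_x^{2s}V(o,r_x))$. Together with $\int\phi\le CV(o,R)$, this gives \eqref{eq:3.1}.
$\Box$
\vspace{5pt}

For bounded functions $f$ and $g$ we define
\begin{align*}
\E(f,g)&:=\frac14\iint(f(x)-f(y))(g(x)-g(y))(\phi(x)+\phi(y))\,\nu_\eps(x,y)\,dy\,dx,\\
{\mathcal B}f(x)&:=\frac12\int(f(x)-f(y))(\phi(x)-\phi(y))\,\nu_\eps(x,y)\,dy.
\end{align*}
The symmetry of $\nu_\eps$, the Cauchy--Schwarz inequality and \eqref{eq:3.1} yield
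\begin{equation}
\label{eq:3.2}
\int\phi\,gA_\eps f=\E(f,g)+\int g\,{\mathcal B}f,\qquad
\int\frac{({\mathcal B}f)^2}\phi\le C_0R^{-2s}\E(f,f).
\end{equation}
Taking $g=f$ and using Young's inequality, we get
\begin{equation}
\label{eq:3.3}
\frac12\E(f,f)\le\int\phi\,fA_\eps f+\frac{C_0}2R^{-2s}\int\phi f^2.
\end{equation}

The next lemma is the only place in this section where the volume growth and the restriction on $p$
are used.

\begin{lemma}
\label{Lemma:3.2}
Under the assumptions of Theorem~\ref{Theorem:1.1}, $\partial_tu\ge0$.
\end{lemma}
{\bf Proof.}
Fix $t_0<0$. For $t\le t_0$ put
$$
m(x,t):=\min_{t\le t'\le t_0}u(x,t'),\qquad z:=u-m.
$$
Then $0\le z\le u$ and $z(t_0)=0$. Since $m$ is nondecreasing in $t$, it is enough to prove that $z\equiv0$.

Both functions are continuous, and locally Lipschitz in $t$ uniformly in $x$.
If $z(x,t)>0$, then $m(x,\cdot)$ is constant near $t$. Also $z_t=0$ almost everywhere on $\{z=0\}$.
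Therefore, almost everywhere,
\begin{equation}
\label{eq:3.4}
m_t\ge0,\qquad zm_t=0,\qquad u_tz_t=z_t^2,\qquad u^pz_t=\partial_t\frac{u^{p+1}-m^{p+1}}{p+1}.
\end{equation}
Let $\tau>|t_0|$ and $R^{2s}=L\tau$, where $L\ge1$ will be fixed below. Take $\phi$ from
Lemma~\ref{Lemma:3.1} and put
$$
Z:=\int_{-\tau}^{t_0}\!\int\phi z_t^2\,dx\,dt<\infty.
$$
In Steps 1 and 2, $o(1)$ refers to $\eps\to0$ with $\tau$ fixed. By Lemma~\ref{Lemma:2.2},
\begin{equation}
\label{eq:3.5}
u_t+A_\eps u=u^p+o(1)\qquad\mbox{uniformly on}\quad X\times[-\tau,t_0].
\end{equation}

\noindent{\it Step 1: the energy inequality.}
We multiply \eqref{eq:3.5} by $\phi z_t$. By \eqref{eq:3.2},
$$
\int\phi z_tA_\eps u=\frac d{dt}\Big[\frac12\E(z,z)+\int\phi zA_\eps m\Big]
+\int z_t\,{\mathcal B}z-\int\phi zA_\eps m_t.
$$
The last term has a sign, because \eqref{eq:3.4} gives
$$
-zA_\eps m_t=\eps^{-1}z\,S(\eps)m_t\ge0.
$$
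Hence the function
$$
H(t):=\frac12\E(z,z)+\int\phi zA_\eps m-\int\phi\,\frac{u^{p+1}-m^{p+1}}{p+1}
$$
satisfies
$$
H'+\int\phi z_t^2\le-\int z_t\,{\mathcal B}z+o(1)
\le\frac12\int\phi z_t^2+\frac{C_0}{2L\tau}\E(z,z)+o(1).
$$
Since $H(t_0)=0$, we obtain
\begin{equation}
\label{eq:3.6}
Z\le2H(-\tau)+\frac{C_0}{L\tau}\int_{-\tau}^{t_0}\E(z,z)\,dt+o(1).
\end{equation}
By \eqref{eq:3.3} and $m\le u$, we have $H\le\int\phi zA_\eps u+C\tau^{-1}\int\phi z^2$.
At time $-\tau$, \eqref{eq:1.3} and \eqref{eq:2.7} give $z\le C\tau^{-\beta}$ and
$|Au|\le C\tau^{-\beta-1}$. Thus
\begin{equation}
\label{eq:3.7}
H(-\tau)\le C\tau^{-\beta-1}\int\phi\,z(-\tau)\,dx+o(1).
\end{equation}

\noindent{\it Step 2: the localization error.}
Suppose that $z(x,t)>0$, and choose $t'\in(t,t_0]$ with $m(x,t)=u(x,t')$.
Then $u_t(x,t')\le0$, also in the case $t'=t_0$. Moreover $m(\cdot,t)\le u(\cdot,t')$, with equality at $x$.
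It follows that
$$
A_\eps m(x,t)\ge A_\eps u(x,t')\ge m(x,t)^p+o(1).
$$
Subtracting this from \eqref{eq:3.5} and multiplying by $z$, we find
$$
zA_\eps z\le pu^{p-1}z^2+z|z_t|+o(1).
$$
On $(-\tau,t_0)$, both $u^{p-1}$ and $R^{-2s}$ are at most $C/(t_0-t)$. We now apply \eqref{eq:3.3},
and then Hardy's inequality in $t$, which is available because $z(t_0)=0$. This gives
$$
\int_{-\tau}^{t_0}\E(z,z)\,dt
\le C\tau\int_{-\tau}^{t_0}\!\int\phi\Big(\frac{z^2}{(t_0-t)^2}+z_t^2\Big)dx\,dt+o(1)
\le C_1\tau Z+o(1),
$$
where $C_1$ is independent of $L$, $\tau$ and $\eps$. Fix $L\ge2C_0C_1$ and let $\eps\to0$.
From \eqref{eq:3.6} and \eqref{eq:3.7} we conclude that
\begin{equation}
\label{eq:3.8}
\int_{-\tau}^{t_0}\!\int_{B(o,R)}z_t^2\,dx\,dt\le Z\le C\tau^{-\beta-1}\int\phi\,z(-\tau)\,dx.
\end{equation}

\noindent{\it Step 3: the limit $\tau\to\infty$.}
The condition $p\le p_S(n)$ means that $n/(2s)\le2\beta+1$. So $\int\phi\le C\tau^{2\beta+1}$ for
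large $\tau$. Since $z(-\tau)\le C\tau^{-\beta}$, the right-hand side of \eqref{eq:3.8} is bounded, and
therefore $z_t\in L^2(X\times(-\infty,t_0))$. This in turn gives
$$
\|z(-\tau)\|_2\le\int_{-\tau}^{t_0}\|z_t\|_2\,dt=o(\tau^{1/2})\qquad\mbox{as}\quad\tau\to\infty.
$$
As $\|\phi\|_2\le C\tau^{\beta+1/2}$, the right-hand side of \eqref{eq:3.8} tends to zero.
Hence $z_t=0$ and $z\equiv0$.
$\Box$
\vspace{5pt}

Next we show that monotonicity improves itself.

\begin{lemma}
\label{Lemma:3.3}
Let $p>1$, and let $u$ be a positive ancient solution satisfying \eqref{eq:1.3} and $\partial_tu\ge0$.
Then $\partial_tu\ge u^p$.
\end{lemma}
{\bf Proof.}
Put
$$
\Omega:=\{(x,t):pu^{p-1}\ge1/|t|\},\qquad q:=\min\Big\{1,\inf_\Omega\frac{u_t}{u^p}\Big\}\in[0,1],
\qquad J:=qu^p-u_t.
$$
Since $J\le0$ on $\Omega$, \eqref{eq:2.6} gives $\partial_tJ+AJ\le pu^{p-1}J\le J_+/|t|$.
By \eqref{eq:2.4} and \eqref{eq:1.3},
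$$
\|J_+(t)\|_\infty\le C|t_1|^{-\beta-1}\frac{|t_1|}{|t|}\to0\qquad\mbox{as}\quad t_1\to-\infty.
$$
Thus $J\le0$ everywhere, and it remains to show that $q=1$.

Suppose that $q<1$. Take $(x_j,t_j)\in\Omega$ along which $u_t/u^p\to q$, and rescale at $x_j$ by $|t_j|$.
Lemma~\ref{Lemma:2.3} provides a positive ancient solution $\tilde u$ on a limit space, for which we
keep the notation $S$ and $A$. It satisfies \eqref{eq:1.3}, and
$\tilde J:=q\tilde u^p-\tilde u_t$ is nonpositive and vanishes at $(o,-1)$. By \eqref{eq:2.6},
$$
0=\tilde J(o,-1)\le[S(-1-t)\tilde J(t)](o),\qquad t<-1.
$$
The kernel is positive, so $\tilde J=0$ for $t\le-1$. In other words,
\begin{equation}
\label{eq:3.9}
\tilde u_t=q\tilde u^p,\qquad A\tilde u=(1-q)\tilde u^p\qquad\mbox{for}\quad t\le-1.
\end{equation}
If $q=0$, this contradicts \eqref{eq:1.3}. If $q>0$, put $f:=\tilde u(-1)$, and let
$$
\Psi_h(y):=\big(y^{1-p}+(p-1)h\big)^{-\beta},\qquad h\ge0,
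$$
be the flow of $y'=-y^p$. By \eqref{eq:3.9} we have $\Psi_h(f)=\tilde u(-1-h/q)$, and the function
$\tau\mapsto\Psi_{h+(1-q)\tau}(f)$ solves the linear equation $\partial_\tau W+AW=0$. Hence
$$
S(1)\Psi_h(f)=\Psi_{h+1-q}(f),\qquad h\ge0.
$$
Using this for $h=0$ and $h=1$, we get $S(1)\Psi_1(f)=\Psi_1(S(1)f)$.
Since $\Psi_1$ is strictly concave, equality in Jensen's inequality forces $f$ to be constant.
Then $Af=0$, contrary to \eqref{eq:3.9}.
$\Box$
\vspace{5pt}

\noindent{\bf Proof of Theorem~\ref{Theorem:1.1}.}
We may assume that $u>0$. By Lemmas~\ref{Lemma:3.2} and~\ref{Lemma:3.3}, $u_t\ge u^p$, that is, $Au\le0$.
Put $U(t):=\|u(t)\|_\infty$. The function $\beta U^{1-p}+t$ is nonincreasing because $u_t\ge u^p$,
and it is nondecreasing by comparison with the ODE. Therefore $U(t)=\kappa(T_0-t)^{-\beta}$ for some $T_0\ge0$.

We have to show that $k:=(U-u)/U^p\ge0$ vanishes. Since $U^p-u^p\le pU^{p-1}(U-u)$ and $Au\le0$,
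$$
\partial_tk+Ak\le0,\qquad Ak\ge0.
$$
Suppose that $k(x_0,t_0)>0$. Let $\tau>0$, $t_1:=t_0-\tau$ and $B:=B(x_0,\tau^{1/(2s)})$.
These two inequalities and \eqref{eq:2.3} give, for $x\in B$,
$$
k(x,t_1)\ge[S(L_0\tau)k(t_1)](x)\ge c\,[S(\tau)k(t_1)](x_0)\ge c\,k(x_0,t_0)=:h.
$$
Here $h>0$ is independent of $\tau$. As $U$ is convex, it follows that
$$
u(t_1)\le U(t_1)-hU'(t_1)\le U(t_1-h)\qquad\mbox{on}\quad B.
$$
Now put $\theta(t):=S(t-t_1){\bf 1}_B$ and $\bar u:=\theta\,U(t-h)+(1-\theta)U(t)$.
Then $\bar u(t_1)\ge u(t_1)$ and
$$
\partial_t\bar u+A\bar u=\theta\,U(t-h)^p+(1-\theta)U(t)^p\ge\bar u^p.
$$
By \eqref{eq:2.4}, $u(t_0)\le\bar u(t_0)$. Using \eqref{eq:2.3} again, we obtain
$$
u(x,t_0)\le U(t_0)-c\,\big(U(t_0)-U(t_0-h)\big),\qquad x\in B,
$$
with $c$ independent of $\tau$. Letting $\tau\to\infty$, we get the same bound on all of $X$.
This contradicts the definition of $U(t_0)$, and Theorem~\ref{Theorem:1.1} is proved.
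$\Box$

\section{Proof of Theorem~\ref{Theorem:1.2}}
From now on we write $\sigma:=T-t$.
\vspace{5pt}

\noindent{\bf Proof of Theorem~\ref{Theorem:1.2}.}
Take any $x_j\in X$ and $t_j\to T$, and rescale $u(\cdot,T+\cdot)$ at $x_j$ by $T-t_j$.
By Lemma~\ref{Lemma:2.3}, a subsequence converges to an ancient solution satisfying \eqref{eq:1.3},
on a space with $V(o,R)\le CR^n$ for $R\ge1$. By Theorem~\ref{Theorem:1.1} the limit is constant in
space, solves the ODE, and is at most $\kappa$ at time $-1$. Since the sequences were arbitrary,
\begin{equation}
\label{eq:4.1}
\begin{gathered}
\limsup_{t\to T}\sigma^\beta\|u(t)\|_\infty\le\kappa,\qquad\sigma^{\beta+1}\|u_t-u^p\|_\infty\to0,\\
\sup\big\{\sigma^\beta|u(x,t)-u(y,t)|:d(x,y)\le R\sigma^{\frac1{2s}}\big\}\to0\qquad\mbox{for every $R>0$}.
\end{gathered}
\end{equation}
Together with \eqref{eq:2.5}, this proves (i).

The bounded function $W:=\sigma^\beta u$ satisfies
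\begin{equation}
\label{eq:4.2}
\sigma\,\partial_tW=W^p-\beta W+o(1)\qquad\mbox{as $t\to T$, uniformly in $x$}.
\end{equation}
So, for $t$ close to $T$, $W(a,\cdot)$ can cross a given level other than $0$ and $\kappa$ in only one
direction. Hence $W(a,t)$ converges. Since $1/\sigma$ is not integrable, the limit is $0$ or $\kappa$.
With \eqref{eq:4.1}, this proves (ii).

Finally let $s=1$ and $\ell(a)=0$. Fix $0<\gamma<1/p$, so that $\gamma^\beta<\kappa$.
By \eqref{eq:4.2} and continuity, there are $r>0$ and $t_1<T$ such that $W<\gamma^\beta$ on
$B(a,4r)\times[t_1,T)$. Then
$$
(\partial_t+A)(\sigma^\gamma u)\le C\sigma^{-\beta-1}{\bf 1}_{X\setminus B(a,4r)}.
$$
By the Gaussian upper bound, $S(t-t'){\bf 1}_{X\setminus B(a,4r)}\le Ce^{-c/(T-t')}$ on $B(a,2r)$.
Thus $u\le C\sigma^{-\gamma}$ on $B(a,2r)$. As $p\gamma<1$, formula \eqref{eq:1.2} and the same
tail estimate show that $u$ is bounded on $B(a,r)\times[t_1,T)$. This proves (iii).
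$\Box$
\vspace{5pt}

\noindent{\bf Proof of Corollary~\ref{Corollary:1.1}.}
The hypotheses were checked in Section~2, with $n=N$ in cases (a) and (b), and with $n$ given by
\eqref{eq:2.1} in case (c). A self-similar solution with bounded profile satisfies \eqref{eq:1.3}.
$\Box$

\section{Proof of Theorem~\ref{Theorem:1.3}}
In this section $A=(-\Delta)^s$ on $\R^N$ with $s<1$, and $\Gamma=\Gamma(x-y,t)$.
Rescaling leaves this operator unchanged. On radial functions, $-r^{-1}\partial_r$ intertwines the
Laplacians of $\R^N$ and $\R^{N+2}$. By subordination it also intertwines the semigroups $S(t)$ in
these dimensions, and it maps $\Gamma$ to a constant multiple of the kernel in dimension $N+2$
(see \cite{BJ}). With (K3) this gives
\begin{equation}
\label{eq:5.1}
|D^k\Gamma(x,t)|\le C_k\big(t^{\frac1{2s}}+|x|\big)^{-k}\,\Gamma(x,t).
\end{equation}

We first make sure that Theorem~\ref{Theorem:1.2} applies. We follow the level-set argument of
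\cite{GOX}, which was developed there to extend Quittner's theorem \cite{Q} to $(\partial_t-\Delta)^s$.

\begin{lemma}
\label{Lemma:5.1}
Under the assumptions of Theorem~\ref{Theorem:1.3}, the blow-up is of type~I.
\end{lemma}
{\bf Proof.}
We may assume that $p<p_S(N)$, that is, $\vartheta:=4\beta+2-N/s>0$.
We use the doubling argument of \cite{PQS} in the following form. Let $F$ be a positive function on a
metric space, bounded on the ball $B(P,2L/F(P))$. Then this ball contains a ball $B(P',L/F(P'))$ on
which $F\le2F(P')$, and $F(P')\ge F(P)$. To find $P'$, start from $P$ and move to a point where $F$ has
more than doubled for as long as the conclusion fails.

If the blow-up is not of type~I, we apply this to $F(t)=\|u(t)\|_\infty^{p-1}$ with $L\to\infty$, and
rescale at points where $u$ is almost maximal. Lemma~\ref{Lemma:2.3} then yields a positive bounded
solution on $\R^N\times\R$. We show that there is no such solution.

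If $u$ is one, then $y(t'):=[S(\tau-t')u(t+t')](x)$ satisfies $y'\ge y^p$ by Jensen's inequality.
As in \cite[Lemma~3.1]{FKS}, it follows that
\begin{equation}
\label{eq:5.2}
S(\tau)u(t)\le\kappa\tau^{-\beta},\qquad\mbox{and hence}\qquad\int_{B(0,R)}u(t)\,dx\le CR^{N-2s\beta}.
\end{equation}
Let ${\mathcal Q}_r(P)$ denote the balls of the distance $|x-y|^s+|t-t'|^{1/2}$. They have measure $cr^{N/s+2}$.
\vspace{3pt}

\noindent{\it Step 1.} We claim that there are $L,c>0$ such that $\iint_{{\mathcal Q}_L(0)}u_t^2\ge c$ for every
bounded solution on $\R^N\times\R$ with $u(0,0)=1$ and $u\le4^\beta$ in ${\mathcal Q}_L(0)$.

Otherwise take counterexamples $u_j$ with $L=j$ and $c=1/j$. Consider \eqref{eq:1.2} with $t_1=-1$, $t=0$
and $|x|\le R$. The part of the nonlinear term coming from $B(0,R+1)$ is equicontinuous by (K4).
The rest has gradient at most $Cu_j(x,0)$ by \eqref{eq:5.1}. So, along a subsequence, $u_j(\cdot,0)$
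converges locally uniformly to a bounded function $U$ with $U(0)=1$.

Since $\partial_tu_j\to0$ in $L^2_{loc}$, we also have $u_j\to U$ in $L^2_{loc}(\R^{N+1})$. The tails are
controlled by \eqref{eq:5.2}, so $AU=U^p$ in the sense of distributions. Also $S(\tau)U\to0$ as
$\tau\to\infty$, and therefore $U=\int_0^\infty S(\tau)U^p\,d\tau$. If $N\le2s$, this integral diverges.
If $N>2s$, we get $U=c|x|^{2s-N}*U^p$, which has no positive bounded solution for $1<p<p_S(N)$
\cite{CLO,Li}. This proves the claim.
\vspace{3pt}

\noindent{\it Step 2.} Let $u$ be a positive bounded solution on $\R^N\times\R$, and put
$$
\D(R):=\sup_P\iint_{{\mathcal Q}_R(P)}u_t^2,\qquad{\mathcal P}:=\sup_P\iint_{{\mathcal Q}_1(P)}u^{p+1}.
$$
These quantities are finite by \eqref{eq:2.7}. We apply the doubling argument to $F=u^{1/(2\beta)}$, and then
Step~1 to a translate of $u_\lambda:=\lambda^{2\beta}u(\lambda^{1/s}x,\lambda^2t)$ with $\lambda=1/F(P')$.
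Since $\vartheta>0$, we find for every $r>0$ that
\begin{equation}
\label{eq:5.3}
u(P)>r^{-2\beta}\quad\Longrightarrow\quad\iint_{{\mathcal Q}_{2Lr}(P)}u_t^2\ge cr^{-\vartheta}.
\end{equation}
Let $h=r^{-2\beta}\ge1$. Integration of \eqref{eq:5.3} in $P$ shows that the set $\{u>h\}$ has measure at most
$Cr^{4\beta+4}\D(1)=Ch^{-2p}\D(1)$ in each unit ball. Hence
\begin{equation}
\label{eq:5.4}
{\mathcal P}\le Ch^{p+1}+Ch^{1-p}\D(1),\qquad h\ge1.
\end{equation}
Now take $\phi\asymp(1+|x-o|)^{-N-2s}$ from Lemma~\ref{Lemma:3.1} with $R=1$, and a cutoff function $\zeta(t)\ge0$.
We test \eqref{eq:3.5} with $\zeta\phi u$ and with $\zeta\phi u_t$. By \eqref{eq:3.3} and \eqref{eq:3.2},
\begin{align*}
\int\zeta\,\E(u,u)\,dt&\le C\iint(\zeta+|\zeta'|)\phi\,(u^{p+1}+u^2)+o(1),\\
\iint\zeta\phi u_t^2&\le C\int(\zeta+|\zeta'|)\Big(\E(u,u)+\int\phi u^{p+1}\Big)dt+o(1).
\end{align*}
Using nested cutoffs and letting $\eps\to0$, we get $\D(1)\le C(1+{\mathcal P})$.
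With $h$ large in \eqref{eq:5.4}, this gives $\D(1)\le C(N,s,p)$.
The same bound for $u_\lambda$ reads $\D(\lambda)\le C\lambda^{-\vartheta}$.
Thus $u_t\equiv0$, which contradicts \eqref{eq:5.3}.
$\Box$
\vspace{5pt}

Put $M(t):=\|u(t)\|_\infty$. By Theorem~\ref{Theorem:1.2} we now know that
\begin{equation}
\label{eq:5.5}
\sigma M(t)^{p-1}\to\beta\qquad\mbox{as}\quad t\to T.
\end{equation}
The exact value of this limit gives derivative bounds which are better than those predicted by scaling.

\begin{lemma}
\label{Lemma:5.2}
Assertion {\rm(i)} of Theorem~\ref{Theorem:1.3} holds. Moreover, for $T/2\le t<T$, $k\ge2$ and $\eps>0$,
\begin{equation}
\label{eq:5.6}
|\nabla u|\le C\sigma^{-\frac12}u,\qquad|D^ku|\le C_{k,\eps}\,\sigma^{-\frac k2-\eps}u.
\end{equation}
\end{lemma}
{\bf Proof.}
{\it Step 1.} We first show that $|D^ku|\le C_ku$ on compact subintervals of $(0,T)$.
Let $t_1\in(0,T)$ and $\omega:=S(1)u(t_1)$. By (K3) and comparison, $u\asymp\omega$ on compact subintervals of
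$(t_1,T)$. By \eqref{eq:5.1}, $|D^k\omega|\le C_k\omega$, and the operator $f\mapsto\omega^{-1}S(\tau)(\omega f)$ maps
$C_b^j$ to $C_b^k$ with norm at most $C\tau^{-(k-j)/(2s)}$ for $j\le k$ and $\tau\le T$.
By interpolation the same holds between H\"older spaces. The function $f=u/\omega\asymp1$ satisfies the
Duhamel formula for these operators, with source $\omega^{p-1}f^p$. Each use of this formula gains
any number of derivatives less than $2s$. So $f$ is bounded in every $C_b^k$, locally in time, as claimed.
\vspace{3pt}

\noindent{\it Step 2.} For a unit vector $e$, the function $J=-\partial_e^2u$ satisfies
$\partial_tJ+AJ\le pu^{p-1}J$. Since $p\beta=\beta+1$, \eqref{eq:2.4} and \eqref{eq:5.5} give
\begin{equation}
\label{eq:5.7}
\partial_e^2u\ge-C\sigma^{-\beta-1-\eps}
\end{equation}
for any $0<\eps<1-s$. In the formula
\begin{equation}
\label{eq:5.8}
Af(x)=c\int\frac{2f(x)-f(x+y)-f(x-y)}{|y|^{N+2s}}\,dy
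\end{equation}
we split the integral at $|y|=\sqrt\sigma$, and find $Au\le C\sigma^{-\beta-s-\eps}$.
Evaluating the equation at almost maximal points gives $M'\ge M^p-C\sigma^{-\beta-s-\eps}$ almost everywhere.
By \eqref{eq:2.5}, this implies $(\beta M^{1-p})'\le-1+C\sigma^{1-s-\eps}$. Integration over $(t,T)$ yields
\begin{equation}
\label{eq:5.9}
\sigma-C\sigma^{2-s-\eps}\le\beta M^{1-p}\le\sigma.
\end{equation}
In particular, $M^{p-1}-\beta/\sigma$ is integrable up to $T$. Repeating the argument, we obtain \eqref{eq:5.7}
and \eqref{eq:5.9} with $\eps=0$. This proves assertion~(i). Taylor's formula with step $\sqrt\sigma$,
together with \eqref{eq:5.7} and $0\le u\le M$, also gives
\begin{equation}
\label{eq:5.10}
|\nabla u|\le C\sigma^{-\beta-\frac12}.
\end{equation}

\noindent{\it Step 3.} Let $J:=\partial_eu-K\sigma^{-1/2}u$. Then
\begin{align*}
\partial_tJ+AJ&=pu^{p-1}J+K\sigma^{-\frac12}u\Big[(p-1)u^{p-1}-\frac1{2\sigma}\Big]\\
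&\le u^{p-1}\big(p\,\partial_eu-K\sigma^{-\frac12}u\big).
\end{align*}
Where the square bracket is positive we have $u\ge c\sigma^{-\beta}$, so the second line is negative for large $K$,
by \eqref{eq:5.10}. Hence $\partial_tJ+AJ\le pM^{p-1}J_+$ everywhere. By Step~1, $J(T/2)\le0$ for large $K$,
and \eqref{eq:2.4} gives the first bound in \eqref{eq:5.6}.

For $k\ge2$ we argue by induction. Let $\partial^k$ be a derivative of order $k$, let $\lambda:=k/2+\eps>1$, and put
$J:=\pm\partial^ku-K\sigma^{-\lambda}u$. The bounds of lower order, with a smaller $\eps$, give
$|\partial^k(u^p)-pu^{p-1}\partial^ku|\le C\sigma^{-\lambda}u^p$. Therefore
$$
\partial_tJ+AJ-pu^{p-1}J\le\sigma^{-\lambda}u\Big[Cu^{p-1}-K\Big(\frac\lambda\sigma-(p-1)u^{p-1}\Big)\Big].
$$
By \eqref{eq:5.5}, there is $t_1<T$ such that the right-hand side is negative on $[t_1,T)$ for all large $K$.
We conclude by Step~1 and \eqref{eq:2.4}.
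$\Box$
\vspace{5pt}

\noindent{\bf Proof of assertion (ii) of Theorem~\ref{Theorem:1.3}.}
By \eqref{eq:5.6},
\begin{equation}
\label{eq:5.11}
e^{-C|\xi|}u(a,t)\le u(a+\sqrt\sigma\,\xi,t)\le e^{C|\xi|}u(a,t).
\end{equation}
This settles the case $a\notin\Sigma$.

Put $v:=\beta u^{1-p}$, so that $u=\kappa v^{-\beta}$ and $\partial_t(v-\sigma)=u^{-p}Au$.
By \eqref{eq:5.6} and \eqref{eq:5.8}, $\|D^kAu\|_\infty\le C\sigma^{-\beta-s-k/2-\eps}$ for every $\eps>0$.
Let $\gamma:=(1-s)/2$, and for $K>1$ let $\Omega_K(t):=\{x:v(x,t)\le K\sigma\}$.
On this set $u^{-p}\le C_K\sigma^{\beta+1}$, so the Leibniz rule and \eqref{eq:5.6} give
\begin{equation}
\label{eq:5.12}
|\partial_tD^k(v-\sigma)|\le C_K\,\sigma^{\gamma-\frac k2}\qquad\mbox{on}\quad\Omega_K(t),\qquad k=0,1,2.
\end{equation}
In particular, there is $t_K<T$ such that $\partial_t(v-K\sigma)>0$ on $\Omega_K(t)$ for $t\ge t_K$. Thus
\begin{equation}
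\label{eq:5.13}
\Omega_K(t)\subset\Omega_K(t')\qquad\mbox{for}\quad t_K\le t'\le t<T.
\end{equation}

Let $a\in\Sigma$. Then $v(a,t)/\sigma\to1$, and $\nabla v(a,t)\to0$ by \eqref{eq:5.6}.
Integrating \eqref{eq:5.12} up to $T$, we see that $\nabla v(a,t)=O(\sigma^{1/2+\gamma})$ and that $D^2v(a,t)$
has a limit, which we call $2Q_a$.

Fix $R>0$. By \eqref{eq:5.11}, there is $K$ such that $B(a,R\sqrt\sigma)\subset\Omega_K(t)$ for $t$ near $T$.
For $x$ in this ball, \eqref{eq:5.12} and \eqref{eq:5.13} give
$$
|D^2v(x,t)-D^2v(x,t')|\le C(T-t')^\gamma,\qquad t_K\le t'\le t.
$$
We let first $t\to T$, using the continuity of $D^2v(\cdot,t')$, and then $t'\to T$.
It follows that $D^2v(x,t)\to2Q_a$ uniformly on $B(a,R\sqrt\sigma)$. By Taylor's formula,
$$
\sigma^{-1}v(a+\sqrt\sigma\,\xi,t)\to1+Q_a\xi\cdot\xi\qquad\mbox{uniformly for}\quad|\xi|<R.
$$
The limit is at least $1$ by \eqref{eq:5.5}. Hence $Q_a\ge0$, and \eqref{eq:1.4} follows.
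$\Box$
\vspace{5pt}

\noindent{\bf Proof of assertion (iii) of Theorem~\ref{Theorem:1.3}.}
If $\varphi$ vanishes at infinity, then so does $u(t)\le C(t)S(t)\varphi$. So the sets $\Omega_2(t)$ are compact.
They are nonempty by \eqref{eq:2.5}, and nested for $t$ near $T$ by \eqref{eq:5.13}.
Their intersection is $\Sigma$, which is therefore compact and nonempty.

Now let $\varphi$ be radial, nonincreasing and nonconstant. Then $u(t)$ is radial and nonincreasing, so $0\in\Sigma$.
We regard $g:=-r^{-1}\partial_ru\ge0$ as a radial function on $\R^{N+2}$. It is nontrivial and solves
$\partial_tg+(-\Delta)^sg=pu^{p-1}g$ there. In particular $g(y,T/2)\ge c(1+|y|)^{-N-2-2s}$.
Let $Y_\tau$ be the isotropic $2s$-stable process in $\R^{N+2}$ starting at $0$.
The Feynman--Kac formula and Jensen's inequality give
$$
\log g(0,t)\ge{\mathbb E}\log g(Y_{t-T/2},T/2)+\int_{T/2}^t{\mathbb E}\big[p\,u(|Y_{t-t'}|,t')^{p-1}\big]\,dt'.
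$$
The first term is bounded below. Write $\sigma':=T-t'$. By \eqref{eq:2.5}, \eqref{eq:5.11} and $e^{-r}\ge1-r^s$,
the integrand is at least
$$
\frac{\beta+1}{\sigma'}\Big(1-C(\sigma')^{-\frac s2}\,{\mathbb E}|Y_{t-t'}|^s\Big)
\ge\frac{\beta+1}{\sigma'}-C(\sigma')^{\gamma-1},
$$
where we used ${\mathbb E}|Y_\tau|^s=C\tau^{1/2}$. Hence $g(0,t)\ge c\sigma^{-\beta-1}$.
Since $D^2v(0,t)$ is $u(0,t)^{-p}g(0,t)$ times the identity matrix, we conclude that $Q_0>0$.
This finishes the proof of Theorem~\ref{Theorem:1.3}.
$\Box$

\end{document}
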